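\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\hyp}{\mathbb{H}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\dCI}{\dot{C}^\infty}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\title[Resonances and regularity at infinity]{The growth of resonances on
asymptotically hyperbolic manifolds is governed by regularity at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

In this paper we determine how fast the number of resonances of an even
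asymptotically hyperbolic manifold can grow. Such a manifold is the interior
of a compact connected manifold with boundary $X$, of dimension $n\ge2$,
with a metric which near $Y=\pa X$ has the form
\begin{equation}\label{metric}
g=\frac{dx^2+h(\mu)}{x^2},\qquad \mu=x^2 .
\end{equation}
Here $x$ is a boundary defining function and $h(\mu)$ is a family of metrics
on $Y$, smooth up to $\mu=0$. The resolvent
$$
R(\lambda)=(H-\lambda^2)^{-1},\qquad H=\Delta_g-\tfrac{(n-1)^2}{4},\qquad
\im\lambda\gg0,
$$
continues meromorphically to the complex plane, and its poles are the
resonances. Let $N(r)=N_g(r)$ be the number of resonances in
$0<|\lambda|<r$, with multiplicity. Under various extra hypotheses at
infinity one knows that $N(r)=O(r^n)$. To our knowledge it has remained open
whether this bound, or any polynomial bound, holds for all smooth even
metrics; for discussion of the problem see \cite{Zworski,Jezequel}.

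We show that the answer is no, and we find the bound that does hold. Given
any even metric $g$ and any increasing function $\Phi$, there are metrics
conformal to $g$, arbitrarily close to it and with the same Taylor series at
$Y$, for which $N(r)\ge\Phi(r)$ for all large $r$. The estimate
$N(r)=O(\Phi(r))$ in fact fails for a generic conformal factor of this kind
(Theorem~\ref{thm:generic}). In the other direction, we bound $N(r)$ for
every even metric in terms of the first $O(r)$ derivatives of $h$ in $\mu$
(Theorem~\ref{thm:upper}). If $h$ is of Gevrey order $\gamma\ge1$ in $\mu$,
the bound reads
\begin{equation}\label{gevreybound}
N(r)=O\big(r^{\,n+(n-1)(\gamma-1)/2}\big),
\end{equation}
and this order of growth is attained for every $n\geq2$ and $\gamma>1$. No
assumption is made on trapped geodesics.

Both directions have parallels in the treatment of the radiation field by S\'a
Barreto and Wunsch \cite{SBW}. They pass to the time variable $s=t+\log x$,
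in which the rescaled wave operator extends across $x=0$. They conclude that
the phase of the Eisenstein function is the sojourn time, the limiting value
of $s$ along a geodesic. For the upper bound we differentiate the extended
operator about $r$ times in the normal direction, in a collar whose width is
set by the regularity of $h$, and then count states outside the collar. For
the lower bounds we work at the imaginary
frequency $i\sigma$, where oscillation becomes growth. A perturbation placed
at $x=x_0$ has sojourn time $\log x_0$, so its echo is amplified by
$x_0^{-2\sigma}$. For large $\sigma$ this defeats any fixed power of $x_0$.
We obtain the required growth directly, and do not need the calculus of
Fourier integral operators.

The meromorphic continuation is due to Mazzeo and Melrose \cite{MM} and
Guillarmou \cite{Guillarmou}. Vasy \cite{Vasy} gave a proof based on the
extended operator in the variable $\mu$, which is the form used here. For
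metrics of constant curvature near infinity, polynomial bounds were proved
by Guillop\'e and Zworski \cite{GZ}, and the bound $O(r^n)$ follows from
work of Cuevas--Vodev \cite{CV} and Borthwick \cite{Borthwick}. Borthwick
and Philipp \cite{BP} treated certain warped product ends. For general even
metrics, Datchev and Dyatlov \cite{DD} obtained bounds near the real axis.
The closest result to ours is that of J\'ez\'equel \cite{Jezequel}, who
proved $N(r)=O(r^n)$ when the metric is real-analytic near infinity. The case
$\gamma=1$ of \eqref{gevreybound} gives a different proof of this, and needs
analyticity only in the normal variable.

Several ingredients come from elsewhere. Commuting with a transversal vector
field to reach resonances deep in the lower half-plane is Warnick's method
\cite{Warnick}. Our flow, which stops at an interface, is modeled on exterior
complex scaling, and counting by determinants goes back to Melrose
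\cite{Melrose}. Finding imaginary resonances from sign changes of eigenvalues
is an idea of Lax and Phillips \cite{LP}. The sensitivity of resonances to a
small distant bump is familiar for black holes \cite{flea}, and J\'ez\'equel
\cite{JezequelRuelle} showed that Ruelle resonances of smooth hyperbolic
maps can be arbitrarily numerous.

Here are two explicit metrics, to which Theorem~\ref{thm:lower} applies. In
both, $t$ now denotes the distance from a fixed point of $\hyp^n$ and
$g=e^{2f}g_{\hyp}$.

\begin{example}\label{ex:gauss}
Let $f=\delta e^{-t^2}$ with $0<\delta\le1$. With $x=e^{-t}$, the function
$f$ vanishes to infinite order at $x=0$. For small $\delta$ the curvature is
close to $-1$, so no geodesic is trapped. Nevertheless $N(r)\ge e^{cr}$ for
some $c>0$ and all large $r$.
\end{example}

\begin{example}\label{ex:gevrey}
Let $\gamma>1$ and $f=\exp(-(\cosh t)^{2/(\gamma-1)})$. This metric is of
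Gevrey order $\gamma$ at infinity, and for large $r$ the function $N(r)$ lies
between two positive multiples of $r^{\,n+(n-1)(\gamma-1)/2}$.
\end{example}

\section{Even metrics}

\subsection{Resolvent}\label{subsec:res}
After multiplying $x$ by a constant we may assume that \eqref{metric} holds
for $\mu\le2$. We extend $x$ smoothly to $X$ so that $\mu>2$ elsewhere. Let
$\dCI(X)$ be the space of smooth functions vanishing to infinite order at
$Y$, which we call \emph{flat}. The Laplacian is nonnegative, $L^2$ and $H^1$
refer to $g$, and $\ang{u,w}=\int uw\,dg$ is bilinear. We use the following
two facts; see \cite{MM,Guillarmou,Vasy} and \cite[Chapter 5]{DZ}.
\begin{itemize}
\item[(R1)] For each $p>0$, the operator $R(\lambda):x^pL^2\to x^{-p}L^2$
continues meromorphically to $\im\lambda>-p$, with polar parts of finite
rank.
\item[(R2)] For $\lambda$ outside a discrete set and $F\in\dCI(X)$, the
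function $x^{i\lambda-(n-1)/2}R(\lambda)F$ is smooth in $(\mu,y)$ up to
$\mu=0$.
\end{itemize}
By analytic continuation, the kernel of $R(\lambda)$ is symmetric, it is real
for imaginary $\lambda$, and $R(\lambda)(H-\lambda^2)u=u$ for
$u\in\dCI(X)$.

The multiplicity of a resonance $\lambda_0\ne0$ is the rank of
$$
\Pi=\frac1{2\pi i}\oint_{\lambda_0}R(\lambda)\,2\lambda\,d\lambda .
$$
The coefficient of $(\lambda^2-\lambda_0^2)^{-j}$ in $R(\lambda)$ is
$(H-\lambda_0^2)^{j-1}\Pi=\Pi(H-\lambda_0^2)^{j-1}$. Thus the ranges of all
polar coefficients lie in the range of $\Pi$, which is annihilated by a power
of $H-\lambda_0^2$. By repeated use of unique continuation, an element of this
range which vanishes on a nonempty open set $\mathcal O$ is zero. Since
$\Pi$ is symmetric, its rank equals that of
$1_{\mathcal O}\Pi1_{\mathcal O}$.

\subsection{Rescaled wave operator}
Write $\pa=\pa_\mu$, let $dy$ be the volume form of $h(0)$, and put
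$$
J=\Big(\frac{\det h(\mu)}{\det h(0)}\Big)^{1/2},\qquad
\varrho=x^{(n-1)/2}J^{-1/2},\qquad\text{so that}\quad
\varrho^2\,dg=\frac{d\mu}{2\mu}\,dy .
$$
A computation gives $\varrho^{-1}H\varrho=-(x\pa_x)^2+\mu\cA(\mu)$, where
$$
\cA=J^{1/2}\Delta_hJ^{-1/2}-(n-1)\pa\log J+\mu(\pa\log J)^2
+2\pa(\mu\,\pa\log J)
$$
is a smooth family of operators on $Y$. Hence, with $\nu=-i\lambda$,
\begin{equation}\label{P}
(H+\nu^2)(\varrho x^\nu U)=\varrho x^\nu\mu\,P(\nu)U,\qquad
P(\nu)=-4\pa\mu\pa-4\nu\pa+\cA .
\end{equation}
Up to the factor $-x$ and conjugation by $J^{1/2}$, this is the rescaled wave
operator of \cite{SBW} acting on functions $e^{\nu s}U$.

We measure the regularity of the metric by the numbers
$$
M_k=\max\bigg(1,\ \max_{1\le j\le k}\ \sup_{0\le\mu\le1}
\Big(\frac1{j!}\norm{\pa^j\cA(\mu)}_{H^1(Y)\to H^{-1}(Y)}\Big)^{1/j}\bigg).
$$
We say that $g$ is of \emph{Gevrey order $\gamma$ at infinity} if it has a
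normal form \eqref{metric} with
$\norm{\pa^jh(\mu)}_{C^1(Y)}\le C^{j+1}j!^\gamma$ for all $j$ and all small
$\mu$. After rescaling $x$ we may suppose this holds for $\mu\le2$. Such
bounds are preserved by products, by $\pa$, and by composition with analytic
functions. They therefore hold for the coefficients of the quadratic form of
$\cA$, and so $M_k\le Ck^{\gamma-1}$.

\begin{theorem}\label{thm:upper}
For every even asymptotically hyperbolic metric there is a constant $C$ such
that, for all large integers $k$,
$$
N(k/4)\le C\,k^n\,M_k^{(n-1)/2}.
$$
In particular \eqref{gevreybound} holds if $g$ is of Gevrey order
$\gamma\geq1$ at infinity.
\end{theorem}

\begin{proof}
Let $\eps\in(0,1/12)$ be a small number to be fixed later, and set
$$
\mu_0=1/M_k,\qquad I=(0,\mu_0),\qquad \tau=\frac{k}{\eps\mu_0},\qquad
\zeta=\nu+k .
$$
We take $\zeta$ in the region $\Sigma=\{|\arg\zeta|<\pi/6,\ |\zeta|>k/2\}$
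and $k$ large, so that $a=\re\zeta\ge1$. Constants are independent of $k$ and
$\zeta$, and until $\eps$ is fixed they are independent of $\eps$. The plan is
to conjugate $H+\nu^2$ into a perturbation of the coercive operator
$H+\zeta^2$.

\medskip
\emph{Step 1: a transversal vector field.} On $I$ let
$$
Z=(1-\mu/\mu_0)\,\pa,\qquad \mu_\theta=\mu_0-e^{-\theta/\mu_0}(\mu_0-\mu),
$$
so that $\mu\mapsto\mu_\theta$ is the flow of $Z$. We have
\begin{equation}\label{Z}
\pa Z=(Z-\mu_0^{-1})\pa,\qquad \pa=Z+\frac{\mu}{\mu_0}\pa .
\end{equation}
On functions smooth on $\overline I\times Y$, the operator $\tau-Z$ has the
inverse
$$
TV(\mu)=\int_0^\infty e^{-\tau\theta}V(\mu_\theta)\,d\theta,
\qquad\text{and}\quad ZT=\tau T-1 .
$$
Put $|V|_b^2=\int_I\mu^b\norm{V(\mu)}^2_{L^2(Y)}d\mu$. Define $|V|_{b,\pm}$ in
the same way with $H^{\pm1}(Y)$ in place of $L^2(Y)$, and let
$$
[V]=|\pa V|_{a+1}+|\zeta|\,|V|_{a-1}+|V|_{a,+}.
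$$
For $\theta\ge0$ we have $\mu_\theta\ge\mu$ and
$\pa\mu_\theta=e^{-\theta/\mu_0}$. Composition with the flow therefore has
norm at most $e^{\theta/(2\mu_0)}$ for $|\cdot|_b$ and $|\cdot|_{b,+}$ when
$b\ge0$, and also for $[\,\cdot\,]$. In each of these norms
\begin{equation}\label{T}
\norm{T}\le2/\tau,\qquad \norm{(1\pm T/\mu_0)^i-1}\le C\eps\quad(0\le i\le k).
\end{equation}
Define
$$
\Theta=\frac1k\sum_{0\le i<k}(1-T/\mu_0)^i,\qquad
\Theta_1=-\frac1{k\tau\mu_0}\sum_{0\le l<i<k}(1-T/\mu_0)^l,\qquad
\Xi=\Theta_1-\Theta .
$$
These operators have norm at most $C$. Since $\Theta=1+\tau T\Theta_1$,
\begin{equation}\label{Theta}
(1-T/\mu_0)^k=1-\frac{k}{\mu_0}T\Theta,\qquad (1-\tau T)\Theta=1+\tau T\Xi .
\end{equation}

\medskip
\emph{Step 2: the conjugated equation.} Let $\mathcal O=\{\mu>1\}$ and
$F\in C_c^\infty(\mathcal O)$, and let $u=R(\lambda)F$ with $\lambda$ as in
(R2). In the collar $u=\varrho x^\nu U$, where $U$ is smooth up to $\mu=0$.
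In a neighborhood of $\{\mu\le1\}$ it satisfies
\begin{equation}\label{flux}
\pa\big(4\mu\pa U+4\nu U\big)=\cA U .
\end{equation}
Let $W(z)=(1-z/\tau)^k$, and put $V=W(Z)U$ on $I$ and $V=U$ for
$\mu\ge\mu_0$. Since $Z$ vanishes at $\mu_0$, the operator $W(Z)$ does not
change the value of a function there. In particular $V$ is continuous.

By \eqref{Z} we have $\mu\pa=\mu_0(\pa-Z)$ and
$$
W(Z)\pa U=\pa\,W(Z+\mu_0^{-1})U=\pa(1-T/\mu_0)^kV .
$$
Together with \eqref{Theta}, this gives on $I$
$$
W(Z)(\mu\pa U)=\mu\pa V-k\,\pa T\Theta V=\mu\pa V+G+B_1V,
$$
where
$$
G=-kZT\Theta V=kV+k\tau T\Xi V,\qquad B_1=-k\frac{\mu}{\mu_0}\pa T\Theta .
$$
The first expression for $G$ shows that $G=0$ at $\mu_0$. The second shows that
$$
\pa G=k\,\pa V+B_2V,\qquad B_2=k\tau\,\pa T\Xi .
$$
Next, Leibniz's formula gives $W(Z-\mu_0^{-1})(\cA U)=\cA V+B_3V$, with
$$
B_3=\sum_{i=0}^k(-1)^i\binom ki(Z^i\cA)\,T^i(1+T/\mu_0)^{k-i}-\cA .
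$$

Now apply $W(Z-\mu_0^{-1})$ to \eqref{flux} on $I$, and use
$W(Z-\mu_0^{-1})\pa=\pa W(Z)$. The function
$$
4\mu\pa V+4\nu V+4\cdot1_I(G+B_1V)
$$
equals $W(Z)(4\mu\pa U+4\nu U)$ on $I$ and $4\mu\pa U+4\nu U$ beyond $\mu_0$.
It is thus continuous at $\mu_0$, and its derivative is $\cA V+1_IB_3V$. As
$G$ vanishes at $\mu_0$, we obtain the following identity of distributions,
valid across $\mu=\mu_0$:
\begin{equation}\label{conj}
P(\zeta)V+4k(1-1_I)\pa V-4\pa(1_IB_1V)-4\cdot1_IB_2V+1_IB_3V=0 .
\end{equation}

Set $v=\varrho x^\zeta V$ in the collar and $v=x^ku$ on $\{\mu>\mu_0\}$. The
two definitions agree where both apply, and $v\in H^1$ because $\re\zeta>0$.
Let
$$
B_0=x^k(H+\nu^2)x^{-k}-(H+\zeta^2).
$$
This is a first order operator, and in the collar
$B_0v=\varrho x^\zeta\mu\cdot4k\,\pa V$. For arbitrary $v,w\in H^1$, write
$V=x^{-\zeta}\varrho^{-1}v$ and $\Psi=x^\zeta\varrho^{-1}w$, and define
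$B(\zeta)$ by
$$
\ang{B(\zeta)v,w}=\int_{\mu>\mu_0}(B_0v)\,w\,dg
+\frac12\int_I\int_Y\big(4B_1V\,\pa\Psi-4B_2V\,\Psi+B_3V\,\Psi\big)\,dy\,d\mu .
$$
With $Q(\zeta)=H+\zeta^2+B(\zeta)$, equations \eqref{P} and \eqref{conj} say
that the particular function $v$ constructed above satisfies
\begin{equation}\label{Qv}
Q(\zeta)v=x^kF,\qquad v=x^kR(\lambda)F\ \text{ on }\mathcal O .
\end{equation}

\medskip
\emph{Step 3: estimates.} Let
$\norm{v}_\zeta^2=\norm{dv}^2+|\zeta|^2\norm v^2$ and
$\omega=\min(1,\mu/\mu_0)$. We claim that
\begin{equation}\label{Bbound}
|\ang{B(\zeta)v,w}|\le C\big(\eps\norm w_\zeta+\eps^{-1}k\norm{\omega w}\big)
\norm v_\zeta .
\end{equation}
From the definitions of $V$ and $\Psi$,
$$
[V]\le C\norm v_\zeta,\qquad
|\pa\Psi|_{1-a}+|\Psi|_{-a,+}\le C\norm w_\zeta,\qquad
|\Psi|_{1-a}\le C\mu_0\norm{\omega w}.
$$
The functions $|d\log x|_g$ and $\Delta_g\log x$ are bounded, and
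$|\nu^2-\zeta^2|\le Ck|\zeta|$. Hence $\norm{B_0v}\le Ck\norm v_\zeta$, and
$\omega=1$ on the region where $B_0$ is used. By \eqref{T},
$$
|B_1V|_{a-1}=\frac{k}{\mu_0}|\pa T\Theta V|_{a+1}\le C\eps[V].
$$
By the second identity in \eqref{Z},
$B_2=k\tau(\tau T-1)\Xi+k\tau(\mu/\mu_0)\pa T\Xi$, so
$$
|B_2V|_{a-1}\le C\Big(\frac{k\tau}{|\zeta|}+\frac k{\mu_0}\Big)[V]
\le\frac{Ck}{\eps\mu_0}[V].
$$

To treat $B_3$, note that $Z^i\cA(\mu)$ is the $i$th derivative of
$\cA(\mu_\theta)$ at $\theta=0$. For $i\le k$ it is unchanged if we replace
$\cA$ by its Taylor polynomial of degree $k$ at $\mu$. By the choice of
$\mu_0$, this polynomial has norm at most $C$ on the complex disc of radius
$\mu_0/2$ about $\mu$. That disc contains $\mu_\theta$ for all complex
$\theta$ with $|\theta|\le\mu_0/3$. Cauchy's estimates now give
$\norm{Z^i\cA}\le C\,i!\,(3/\mu_0)^i$, and therefore
$$
|B_3V|_{a,-}\le C\Big(\eps+\sum_{i\ge1}(6\eps)^i\Big)|V|_{a,+}\le C\eps[V].
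$$
The Cauchy--Schwarz inequality yields \eqref{Bbound}. For $v,w$ smooth and
compactly supported, $\ang{B(\zeta)v,w}$ is holomorphic in $\zeta$. So by
\eqref{Bbound}, $Q(\zeta):H^1\to H^{-1}$ is holomorphic on $\Sigma$.

For large $k$ we have $\re\ang{(H+\zeta^2)v,\bar v}\ge\frac13\norm v^2_\zeta$
on $\Sigma$. We now fix $\eps$ so small that \eqref{Bbound} gives
\begin{equation}\label{garding}
\re\ang{Q(\zeta)v,\bar v}\ge\tfrac14\norm v_\zeta^2-C_1k^2\norm{\omega v}^2 .
\end{equation}

\medskip
\emph{Step 4: counting.} Let $\delta>0$ be small. The metric $g$ has bounded
geometry, and the unit neighborhood of $\{\mu\ge\delta\mu_0\}$ has volume at
most $C(\delta\mu_0)^{-(n-1)/2}$. We may thus cover
$\{\mu\ge\delta\mu_0\}$ by
$$
N_k\le C_\delta\,k^nM_k^{(n-1)/2}
$$
balls of radius $\delta/k$, with overlap bounded independently of $\delta$
and $k$. Let $e_i$ be their indicator functions, normalized in $L^2$. Since
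$\omega\le\delta$ off the balls, the Poincar\'e inequality gives
$$
k^2\norm{\omega v}^2\le C\delta^2\norm v_\zeta^2+k^2\sum_i|\ang{v,e_i}|^2 .
$$
Let $K=C_1k^2\sum_i e_i\otimes e_i$. This operator has rank at most $N_k$ and
norm at most $Ck^2$ on $L^2$. Fixing $\delta$ small, we get from
\eqref{garding}
$$
\re\ang{(Q(\zeta)+K)v,\bar v}\ge\tfrac18\norm v_\zeta^2 .
$$
Hence $Q+K$ is invertible on $\Sigma$, and
$\norm{K(Q+K)^{-1}}_{L^2\to L^2}\le Ck^2/|\zeta|^2$. It follows that the
holomorphic function
$$
D(\zeta)=\det\big(1-K(Q(\zeta)+K)^{-1}\big)
$$
satisfies $|D|\le e^{CN_k}$ on $\Sigma$. Also $|D(\kappa k)|\ge2^{-N_k}$ for
a large constant $\kappa$. The domain $k^{-1}\Sigma$ does not depend on $k$.
Mapping it conformally to a disc centered at the image of $\kappa$ and
applying Jensen's formula, we find that $D$ has at most $CN_k$ zeros in
$|\zeta-k|\le k/4$.

Finally, by \eqref{Qv} we have the identity of meromorphic families
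$$
1_{\mathcal O}R(\lambda)1_{\mathcal O}
=1_{\mathcal O}\,x^{-k}(Q+K)^{-1}\big(1-K(Q+K)^{-1}\big)^{-1}x^k\,1_{\mathcal O},
\qquad \zeta=k-i\lambda .
$$
We use the Gohberg--Sigal factorization \cite[Appendix C]{DZ}. Near a zero
$\zeta_0$ of $D$, it says that $1-K(Q+K)^{-1}$ equals
$P_0+\sum_j(\zeta-\zeta_0)^{m_j}P_j$ up to invertible holomorphic factors on
both sides. Here the $P_j$, $j\geq1$, are disjoint projections of rank one,
$P_0=1-\sum_{j\geq1} P_j$, and $\sum m_j$ is the order of the zero. If the inverse
is multiplied on both sides by holomorphic families, the residue therefore has
rank at most $\sum m_j$. By \S\ref{subsec:res}, the multiplicity of each
resonance in $0<|\lambda|<k/4$ is at most the order of the corresponding zero
of $D$. This proves the theorem.
\end{proof}

\section{Conformal perturbations}

\subsection{Birman--Schwinger operator}
Let $f\in\dCI(X)$ be real and let $\tilde g=e^{2f}g$. The normal form of
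$\tilde g$ has the same Taylor series at $Y$ as that of $g$, so $\tilde g$ is
again an even metric. With $\alpha=(n-2)/2$, we have
$$
e^{(\alpha+2)f}(H_{\tilde g}-\lambda^2)e^{-\alpha f}=H-\lambda^2+q(\lambda),
$$
where $q(\lambda)$ is the flat potential
\begin{equation}\label{q}
q(\lambda)=-\alpha\Delta_gf+\alpha^2|df|_g^2
-\Big(\lambda^2+\frac{(n-1)^2}4\Big)(e^{2f}-1).
\end{equation}
Put $R_q=e^{\alpha f}R_{\tilde g}\,e^{-(\alpha+2)f}$. By continuation from the
upper half-plane,
\begin{equation}\label{resid}
R=R_q\,(1+qR)
\end{equation}
as meromorphic families on the weighted spaces of (R1).

Suppose that $\sigma>0$, and that $\eta\,q(-i\sigma)\ge0$ for a sign
$\eta=\pm1$. We then set $b=(\eta\,q(-i\sigma))^{1/2}$ and
$$
\cK(\sigma)=1+\eta\,b\,R(-i\sigma)\,b .
$$
If $-i\sigma$ is not a resonance of $g$, then by (R1) and local elliptic
regularity $\cK(\sigma)$ is a self-adjoint compact perturbation of the
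identity on $L^2$. It is norm continuous in $\sigma$ on any interval where
these conditions hold.

\begin{lemma}\label{lem:bs}
\textup{(1)} In this situation $-i\sigma$ is a resonance of $\tilde g$ of
multiplicity at least $\dim\ker\cK(\sigma)$.

\noindent\textup{(2)} For each integer $m\ge1$ there is $\delta=\delta(g,m)>0$
such that $N_{\tilde g}(m)\ge N_g(m)$ whenever $f$ is flat and
$\norm f_{C^{2m}(X)}\le\delta$.
\end{lemma}

\begin{proof}
(1) Let $\lambda_0=-i\sigma$, $\phi\in\ker\cK(\sigma)$ and $F=b\phi$. Then
$(1+qR)F$ is holomorphic near $\lambda_0$ and vanishes at $\lambda_0$. By
\eqref{resid}, the function $u=R(\lambda_0)F$ lies in the sum of the ranges of
the polar coefficients of $R_q$. By \S\ref{subsec:res}, $e^{-\alpha f}u$ then
lies in the range of the residue $\Pi$ of $\tilde g$. The map $\phi\mapsto u$
is injective, since $\phi=-\eta bu$.

(2) Surround the resonances of $g$ in $0<|\lambda|<m$ by small circles, which
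bound disjoint discs in that set. On the circles
$|q|\le Cx^{2m}\norm f_{C^{2m}}$ for $\norm f_{C^{2m}}\le1$. By (R1) with
$p=m$ and a Neumann series, $R_q\to R$ uniformly on the circles as
$\norm f_{C^{2m}}\to0$. Rank is lower semicontinuous, so for small $f$ each
integral $\oint R_q\,2\lambda\,d\lambda$ has rank at least the multiplicity
of the enclosed resonance of $g$. This rank is at most the total multiplicity
of the enclosed resonances of $\tilde g$.
\end{proof}

\subsection{Eisenstein function on hyperbolic space}
In polar coordinates the hyperbolic metric is
$g_\hyp=dt^2+\sinh^2t\,d\omega^2$. It has the form \eqref{metric} with
$x=e^{-t}$ and $h=\frac14(1-\mu)^2d\omega^2$.

\begin{theorem}\label{thm:lower}
Let $f=f(t)$ be a smooth radial function on $\hyp^n$ which is flat at infinity
and nonincreasing in $t$. Assume that $0<f\le1$ and $\Delta_{\hyp}f\le Cf$.
Put
$$
L_k=\max_{t\ge0}\ e^{t}f(t)^{1/(2k)} .
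$$
Then there is $c>0$ such that, for all large integers $k$, the metric
$e^{2f}g_\hyp$ has at least $c\,k^nL_k^{n-1}$ resonances in the segment
$-i[k,2k]$.
\end{theorem}

\begin{proof}
By \eqref{q}, for large $\sigma$ we have
\begin{equation}\label{qpos}
f\le q(-i\sigma)\le C\sigma^2,
\end{equation}
so we may take $\eta=1$. We decompose into spherical harmonics of degree
$\ell$, and put $\Lambda=\ell+\frac{n-1}2$. After conjugation by
$(\sinh t)^{(n-1)/2}$, the operator $H+\nu^2$ becomes
$$
-\pa_t^2+\frac{\Lambda(\Lambda-1)}{\sinh^2t}+\nu^2\qquad\text{on }L^2(0,\infty).
$$
Let $w_\nu\sim t^\Lambda$ be its regular solution, and let $e_\nu$ be the
solution given by $e^{-\nu t}$ times a power series in $e^{-2t}$ with constant
term $1$. These are hypergeometric functions. For $\nu\notin\mathbb Z$,
Gauss's connection formula reads
$$
w_\nu=w_{-\nu}=c(\nu)e_{-\nu}+c(-\nu)e_\nu,\qquad
c(\nu)=C_\Lambda\frac{\Gamma(\nu)}{\Gamma(\nu+\Lambda)} .
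$$
The component $R_\ell(i\nu)$ of the resolvent has kernel
$w_\nu(t_<)e_\nu(t_>)/(2\nu c(\nu))$, where $t_<$ and $t_>$ are the smaller
and larger of the two variables.

For $0<\sigma<\Lambda$ let $E=w_\sigma/c(\sigma)$. This is the component of the
Eisenstein function normalized by $E\sim e^{\sigma t}$ as $t\to\infty$, and it
is positive. Subtracting the two kernels and using the reflection formula for
$\Gamma$, we find
\begin{equation}\label{jump}
R_\ell(-i\sigma)=R_\ell(i\sigma)+\beta_\sigma\sin(\pi\sigma)\,E\otimes E,\qquad
\beta_\sigma=\frac{\Gamma(\sigma)^2\,\Gamma(\Lambda-\sigma)}
{2\pi\,\Gamma(\Lambda+\sigma)} .
\end{equation}
By continuity this holds for integer $\sigma$ too. Stirling's inequality and
the bound $(\log\Gamma)'(z)\le\log z$ give
\begin{equation}\label{beta}
\beta_\sigma\ge\frac1\sigma\Big(\frac{\sigma}{2e\Lambda}\Big)^{2\sigma}.
\end{equation}

We also need a lower bound for $E$. The function
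$E_0=e^{\sigma t}\tanh^\Lambda(t/2)$ satisfies
$$
\frac{E_0''}{E_0}-\sigma^2-\frac{\Lambda(\Lambda-1)}{\sinh^2t}
=\Lambda\,\frac{2\sigma\sinh t+1-\cosh t}{\sinh^2t}\ge0\qquad(\sigma\ge\tfrac12).
$$
Thus $E_0'E-E_0E'$ is nondecreasing, and it vanishes at $t=0$. So $E_0/E$
increases to its limit $1$, and
\begin{equation}\label{E}
E(t)\ge E_0(t)\ge\exp(\sigma t-3\Lambda e^{-t})\qquad\text{when }e^{-t}\le\tfrac12 .
\end{equation}

Let the maximum defining $L_k$ be attained at $t_k$. Then $e^{t_k}\ge L_k$,
and $L_k\to\infty$ because $f>0$. Suppose that
\begin{equation}\label{range}
k\le\sigma\le2k<\Lambda\le\tfrac12e^{-3}kL_k .
\end{equation}
For $t_k-1\le t\le t_k$ we have $\Lambda e^{-t}\le\frac12e^{-2}k$, and hence
$\sigma e^t/(2e\Lambda)\ge1$. By \eqref{qpos}, \eqref{beta} and \eqref{E}, for
such $t$,
$$
\beta_\sigma\,b^2E^2\ge\frac{f(t_k)}{2k}
\Big(\frac{ke^{t_k-1}}{2e\Lambda}\Big)^{2k}e^{-k}
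=\frac{e^{-k}}{2k}\Big(\frac{kL_k}{2e^2\Lambda}\Big)^{2k}\ge\frac{e^k}{2k}.
$$
Therefore $\beta_\sigma\norm{bE}^2\ge e^k/(2k)$. On the other hand $H\ge0$ on
$\hyp^n$, so $0\le bR_\ell(i\sigma)b\le C$ by \eqref{qpos}.

Let $\cK_\ell(\sigma)$ be the corresponding component of $\cK(\sigma)$, and let
$j$ be an odd integer with $k\le j<2k$. By \eqref{jump},
$\cK_\ell(j)\ge1$. At $\sigma=j+\frac12$ we have $\sin\pi\sigma=-1$, so for
large $k$
$$
\ang{\cK_\ell(\sigma)bE,bE}\le\big(1+C-\beta_\sigma\norm{bE}^2\big)\norm{bE}^2<0 .
$$
By continuity $\cK_\ell(\sigma)$ has a kernel for some
$\sigma\in(j,j+\frac12)$. The resonances of $\hyp^n$ lie in
$-\frac i2\mathbb Z$, so Lemma~\ref{lem:bs}(1) applies at this point. Kernels
belonging to different spherical harmonics are orthogonal. There are at least
$ck$ choices of $j$, and the harmonics allowed by \eqref{range} span a space
of dimension at least $c(kL_k)^{n-1}$. The theorem follows.
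\end{proof}

We can now justify the examples. For $f=e^{-\varphi(t)}$ we have
$$
-\Delta_\hyp f=\big(\varphi'^2-\varphi''-(n-1)\varphi'\coth t\big)f .
$$
In both examples the bracket is bounded below, so the theorem applies. In
Example~\ref{ex:gauss}, taking $t=k$ shows that $L_k\ge ce^{k/2}$. In
Example~\ref{ex:gevrey}, taking $t$ with $\varphi(t)=k$ shows that
$L_k\ge ck^{(\gamma-1)/2}$, which gives the lower bound claimed there.

For the upper bound in Example~\ref{ex:gevrey}, note that
$\sech_0:=(\cosh t)^{-2}=4\mu/(1+\mu)^2$ is analytic in $\mu$, and that
$z\mapsto\exp(-z^{-1/(\gamma-1)})$ is of Gevrey order $\gamma$ up to $z=0$.
So $f$ is of Gevrey order $\gamma$ in $\mu$. The normal form of
$e^{2f}g_\hyp$ is given by
$$
\tilde\mu=\mu\exp\int_0^\mu\frac{e^{f(z)}-1}{z}\,dz,\qquad
\tilde h=e^{2f}\,\frac{\tilde\mu}{\mu}\,h ,
$$
where $f$ is written as a function of $\mu$. Gevrey classes are closed under
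composition and inversion of maps, so $\tilde h$ is of Gevrey order $\gamma$
in $\tilde\mu$. Theorem~\ref{thm:upper} then applies, and
\eqref{gevreybound} is sharp for every $\gamma>1$.

\subsection{Arbitrary manifolds}
Without separation of variables we work at a fixed depth in the lower
half-plane, and send the perturbation to infinity.

\begin{lemma}\label{lem:many}
There is $m_0$, depending only on $n$, with the following property. Let $g$ be
an even metric, and let $m\ge m_0$ and $N_0$ be integers. Then there are real
functions $f$, smooth and compactly supported in the interior of $X$, with
$\norm f_{C^{2m}(X)}$ arbitrarily small, such that $e^{2f}g$ has at least $N_0$
resonances in $-i(m,m+1)$.
\end{lemma}

\begin{proof}
Choose $m<\sigma_1<\sigma_2<m+1$ so that $-i[\sigma_1,\sigma_2]$ contains no
resonance of $g$ and no point of the discrete set in (R2). For a small $x_0>0$
and a sign $\eta$ to be chosen, let
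$$
f=\eta\,\eps\,\phi(\log(x/x_0)),\qquad \eps=x_0^{\sigma_1+\sigma_2},
$$
where $\phi(z)=\exp(-1/(1-z^2))$ for $|z|<1$ and $\phi=0$ otherwise. Then
$\norm f_{C^{2m}}\to0$ as $x_0\to0$. We have $\phi'^2\le C\phi$ and
$\phi''-n|\phi'|\ge-C_n\phi$. So if $m_0$ is large and $x_0$ is small,
\eqref{q} gives
\begin{equation}\label{qphi}
\eps\,\phi(\log(x/x_0))\le\eta\,q(-i\sigma)\le C\eps,\qquad
\sigma_1\le\sigma\le\sigma_2 .
\end{equation}
By (R1) with $\sigma_1<p<(\sigma_1+\sigma_2)/2$, we have
$\norm{\cK(\sigma_1)-1}\le C\eps x_0^{-2p}$, which tends to $0$. Thus
$\cK(\sigma_1)$ is positive. It suffices to show that $\cK(\sigma_2)$ has at
least $N_0$ negative eigenvalues. Indeed, each of the $N_0$ lowest eigenvalues
then vanishes somewhere in $(\sigma_1,\sigma_2)$, and
Lemma~\ref{lem:bs}(1) finishes the proof.

From now on let $\sigma=\sigma_2$ and $R=R(-i\sigma)$. Note that
\begin{equation}\label{indicial}
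(-4\pa\mu\pa\mp4\sigma\pa)\,\mu^{j}=-4j(j\pm\sigma)\,\mu^{j-1},
\end{equation}
and that the coefficient is nonzero for $j\ge1$. Let $\psi\in C^\infty(Y)$ be
real. By \eqref{P}, \eqref{indicial} and Borel's lemma, there is a real
function $w_\psi=\varrho x^\sigma G_\psi$, supported in the collar, with
$G_\psi$ smooth in $(\mu,y)$ and equal to $\psi$ on $Y$, such that
$r_\psi=(H+\sigma^2)w_\psi$ is flat. By (R2),
$$
Rr_\psi=\varrho x^{-\sigma}\widehat G_\psi,\qquad
\widehat G_\psi\text{ smooth in }(\mu,y).
$$
Put $S\psi=\widehat G_\psi|_Y$. This is a scattering operator, as in
\cite{GrahamZworski}. The function $w_\psi$ is unique modulo flat functions,
so $S$ is well defined and linear.

The operator $S$ is injective. If $S\psi=0$, then $\widehat G_\psi$ is flat by
\eqref{indicial}. So $w_\psi-Rr_\psi$ is an $L^2$ solution of
$(H+\sigma^2)u=0$. We may assume $m_0>(n-1)/2$, and then this solution is
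zero. Hence $w_\psi$ is flat and $\psi=0$.

Let $\chi=\chi_0(\log(x/x_0))$, where $\chi_0$ is smooth, equal to $1$ on
$(-\infty,-\frac12]$, and equal to $0$ on $[\frac12,\infty)$. Put
$F_\psi=[H,\chi]w_\psi$, so that $\norm{F_\psi}=O(x_0^\sigma)$. Applying $R$
to $(H+\sigma^2)\big((1-\chi)w_\psi\big)=(1-\chi)r_\psi-F_\psi$, we get
$$
RF_\psi=Rr_\psi-R(\chi r_\psi)-(1-\chi)w_\psi .
$$
Pair this with $F_{\psi'}$. The second term contributes $O(x_0^\infty)$ by
(R1), and the third contributes $O(x_0^{2\sigma})$. For the first we use
$[\varrho^{-1}H\varrho,\chi]=-\chi_0''-2\chi_0'\,x\pa_x$ and
$\int(-\chi_0''-2\sigma\chi_0')\,dz=2\sigma$. We find that
\begin{equation}\label{limit}
\lim_{x_0\to0}\ang{RF_\psi,F_{\psi'}}=2\sigma\int_Y(S\psi)\,\psi'\,dy .
\end{equation}
The right side is a real symmetric bilinear form, since $R$ is real and
symmetric. It is nondegenerate because $S$ is injective, and $C^\infty(Y)$
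has infinite dimension. By Gram--Schmidt there are $2N_0$ mutually orthogonal
vectors on each of which the form is nonzero. So we can choose $\eta$ such
that $\eta$ times the form is negative definite on a space of dimension $N_0$.

By \eqref{qphi}, $b^2\ge c\eps$ on the support of $F_\psi$. For $\psi$ in the
space just chosen, with $w_\psi$ taken linear in $\psi$,
$$
\ang{\cK(\sigma_2)(F_\psi/b),F_\psi/b}
=O(x_0^{\sigma_2-\sigma_1})\norm\psi^2+\eta\ang{RF_\psi,F_\psi}.
$$
By \eqref{limit} this is negative definite for small $x_0$. So
$\cK(\sigma_2)$ has at least $N_0$ negative eigenvalues.
\end{proof}

\begin{theorem}\label{thm:generic}
Let $g$ be an even asymptotically hyperbolic metric, and let
$\Phi:(0,\infty)\to(0,\infty)$ be increasing. Give the space of real
functions in $\dCI(X)$ the $C^\infty$ topology.

\noindent\textup{(1)} The set of $f$ such that $N_{e^{2f}g}(r)\ge\Phi(r)$ for
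all large $r$ is dense.

\noindent\textup{(2)} The set of $f$ such that
$\limsup_{r\to\infty}N_{e^{2f}g}(r)/\Phi(r)=\infty$ is residual.
\end{theorem}

\begin{proof}
(1) Fix a flat $f_*$, an integer $m_1\ge m_0$, and $\delta_{m_1}>0$. Put
$g_{m_1}=e^{2f_*}g$. Suppose that $g_m$ and $\delta_{m_1},\dots,\delta_m$ have
been chosen. By Lemma~\ref{lem:many} there is $f_m$ such that
$g_{m+1}=e^{2f_m}g_m$ satisfies
$$
N_{g_{m+1}}(m+1)\ge\Phi(m+2),\qquad
\norm{f_m}_{C^{2m}}\le2^{-m}\min(\delta_{m_1},\dots,\delta_m).
$$
Let $\delta_{m+1}=\delta(g_{m+1},m+1)$ be as in Lemma~\ref{lem:bs}(2).

The series $f=f_*+\sum f_m$ converges in $\dCI(X)$, and
$\norm{f-f_*}_{C^{2m_1}}\le\delta_{m_1}$. The tail $\sum_{l>m}f_l$ has
$C^{2m+2}$ norm at most $\delta_{m+1}$. So
$N_{e^{2f}g}(m+1)\ge\Phi(m+2)$ for every $m\ge m_1$. As both functions are
increasing, $N_{e^{2f}g}(r)\ge\Phi(r)$ for $r\ge m_1+1$. Since $m_1$ and
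$\delta_{m_1}$ were arbitrary, such $f$ are dense.

(2) For each $j$, consider the set of $f$ such that
$N_{e^{2f}g}(m)\ge j\Phi(m)$ for some integer $m\ge j$. It is open by
Lemma~\ref{lem:bs}(2), and dense by part (1) applied to $j\Phi$. The
intersection of these sets is residual, and is contained in the set in the
statement.
\end{proof}

Note: by Theorem~\ref{thm:upper}, the polynomial bound holds whenever $M_k$
grows polynomially. We do not claim the converse, nor that
Theorem~\ref{thm:upper} is sharp for each individual metric. Evenness has been
used throughout. Without it the resolvent can have essential singularities
\cite{Guillarmou}.

\end{document}
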